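\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathscr B}

\title[Stability of 2D Capillary Bubbles and Drops]{Stability of Translating Capillary Bubbles and Drops in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Benjamin's problem of minimizing the energy of a capillary bubble at fixed volume and impulse in two dimensions. A minimizer exists exactly when the impulse lies below a finite threshold, and it is unique up to translation. The minimizers form the whole branch of steady bubbles that runs from the circle, through McLeod's explicit solution, to pinch-off. Each of them is orbitally stable in the energy space, with a Lipschitz estimate and without a priori bounds on stronger norms. The same holds for drops up to three times as dense as the ambient liquid. The proof rests on a family of sharp inequalities between perimeter, area and added mass.
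\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a single bubble or drop moving through an unbounded ideal liquid in the plane, with surface tension and without gravity. At time $t$ it occupies a Jordan domain $D(t)$, with boundary $\Gamma(t)$ and exterior $\Omega(t)$. Both fluids are incompressible and irrotational. The outer one has no circulation and is at rest at infinity. We choose units in which the outer density and the surface tension equal $1$ and $|D(t)|=\pi$. The inner density is $\rho\ge0$, and $\rho=0$ describes a bubble.

Let $\mathbf n$ be the unit normal pointing out of $D(t)$, $V$ the normal velocity of $\Gamma(t)$, and $\kappa$ its curvature. The outer and inner velocity potentials $\Phi$ and $\Psi$ satisfy
\begin{equation}\label{euler}
\begin{cases}
\Delta\Phi=0\ \text{ in }\Omega(t),\qquad \Delta\Psi=0&\text{in }D(t),\\
\partial_{\mathbf n}\Phi=\partial_{\mathbf n}\Psi=V&\text{on }\Gamma(t),\\
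\partial_t\Phi+\frac12|\nabla\Phi|^2-\rho\big(\partial_t\Psi+\frac12|\nabla\Psi|^2\big)=\kappa+C(t)&\text{on }\Gamma(t).
\end{cases}
\end{equation}
The system is Hamiltonian \cite{Ben87}. It conserves the energy and the Kelvin impulse
\begin{equation}\label{HP}
\cH=|\Gamma|+\frac12\int_\Omega|\nabla\Phi|^2+\frac\rho2\int_D|\nabla\Psi|^2,\qquad
\cP=(\cP_1,\cP_2)=\int_\Gamma(\rho\Psi-\Phi)\,\mathbf n\,ds .
\end{equation}
For the local well-posedness of capillary interface problems see \cite{Amb,CS,SZ}. Free surfaces can touch themselves in finite time despite surface tension \cite{CCFGG}.

Let $\varphi_\Gamma$ be the harmonic function in $\Omega$ with finite Dirichlet integral and $\partial_{\mathbf n}\varphi_\Gamma=\mathbf n\cdot e_1$. The curve $\Gamma$ translates steadily with velocity $ce_1$, and with potentials $\Phi=c\varphi_\Gamma$ and $\Psi=cx_1$, exactly when
\begin{equation}\label{steady}
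\kappa=\tfrac12c^2|\nabla\varphi_\Gamma-e_1|^2+\text{const}\quad\text{on }\Gamma .
\end{equation}
McLeod \cite{McL} found the explicit solution given, up to scale, by $\zeta-\frac23\zeta^{-1}-\frac1{27}\zeta^{-3}$, $|\zeta|=1$. The same equation governs electrified droplets \cite{Gar}. Vanden-Broeck and Keller \cite{VK} and Shankar \cite{Sha} computed a branch of solutions that starts at the circle, passes through McLeod's curve, loses convexity, and ends when the front and rear of the bubble meet. Tanveer \cite{Tan} studied analytical properties of these solutions. Recent rigorous constructions include nearly spherical bubbles and drops \cite{MNS}, nearly circular vortex sheets \cite{MRS}, and planar bubbles related to hollow vortices \cite{KTC}.

Whether steady translation is stable in an ideal liquid has been debated since Hartunian and Sears \cite{HS} predicted an inviscid instability in three dimensions. Benjamin \cite{Ben87} characterized steady translations as critical points of $\cH$ at fixed volume and impulse. This raises the question whether they are minimizers, and therefore stable. Computations by Meiron \cite{Mei} in three dimensions, and by Nie and Tanveer \cite{NT} in two, found linear stability. To our knowledge, neither minimality nor nonlinear stability has been proved for strongly deformed bubbles.

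Our aim is to answer both questions in the plane, along the entire branch. We use the energy--momentum method of Benjamin \cite{Ben72} and Grillakis, Shatah and Strauss \cite{GSS}. For free boundaries this method usually gives conditional stability, in which the solution is assumed to stay bounded in a stronger norm; see Mielke \cite{Mie} for solitary waves and La Scala \cite{LS} for rotating circular drops. We avoid such an assumption by proving global inequalities in place of estimates on a Hessian. When the steady bubble is convex, its Lagrangian is a convex function of the derivative of the normalized exterior conformal map. When it is not, we pass to the square root of that derivative, in the spirit of Carleman's proof of the isoperimetric inequality \cite{Car}. In this variable the Lagrangian has enough convexity to exclude every competitor.

We call $\Gamma$ \emph{admissible} if it is a Jordan curve of class $C^{1,\gamma}$, for some $\gamma\in(0,1)$, enclosing area $\pi$. A \emph{state} is a triple $u=(\Gamma,\Phi,\Psi)$ in which $\Gamma$ is admissible and $\Phi,\Psi$ are harmonic in $\Omega,D$, with finite Dirichlet integrals. Potentials are taken modulo constants, and $\Psi$ is omitted if $\rho=0$. Let $z_\Gamma$ be the conformal map of $E=\{|\zeta|>1\}$ onto $\Omega$ with $z_\Gamma(\infty)=\infty$ and $z_\Gamma'(\infty)>0$. The distance from $u$ to a steady state $\bar u=(\bar\Gamma,\bar\Phi,cx_1)$ is
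\[
d(u,\bar u)=\Big\|\sqrt{z_\Gamma'}-\sqrt{z_{\bar\Gamma}'}\Big\|_{L^2(\partial E)}
+\|\nabla(\Phi\circ z_\Gamma-\bar\Phi\circ z_{\bar\Gamma})\|_{L^2(E)}
+\sqrt\rho\,\|\nabla\Psi-ce_1\|_{L^2(D)} .
\]
It is unchanged when $u$ is translated. It controls $\|z_\Gamma'-z'_{\bar\Gamma}\|_{L^1(\partial E)}$, and hence the Hausdorff distance from $\Gamma$ to a translate of $\bar\Gamma$.

\begin{theorem}\label{main}
Let $0\le\rho\le3$. There is $P_*=P_*(\rho)\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] For $0<P<P_*$, the energy has exactly one minimizer $u_P$, up to translation, among all states with $\cP=Pe_1$. It is a steadily translating solution of \eqref{euler} with analytic boundary. The boundary depends continuously on $P$, tends to the unit circle as $P\to0$, and is McLeod's curve for one value of $P$. Its front and rear points meet as $P\to P_*$.
\item[(ii)] For $P\ge P_*$, the energy has no minimizer among the states with $\cP=Pe_1$.
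\item[(iii)] For every $P\in(0,P_*)$ there are $\varepsilon,C>0$ such that the following holds. If $u(t)$, $0\le t<T$, is a solution of \eqref{euler} that consists of states and conserves $\cH$ and $\cP$, and if $d(u(0),u_P)\le\varepsilon$, then
\[
\sup_{0\le t<T}d(u(t),u_P)\le C\,d(u(0),u_P).
\]
\end{enumerate}
\end{theorem}

No symmetry is imposed on competitors or perturbations, and a perturbation may change the impulse. Part (iii) holds for as long as the solution exists with a Jordan interface. It does not assert global existence. Some upper bound on $\rho$ is needed for the whole branch to consist of unique minimizers; see Remark \ref{heavy}.

The plan of the paper is the following. Section 2 expresses the energy and the steady equation in conformal variables. Section 3 constructs the branch with the explicit bounds that we need, and derives a sharp isoperimetric inequality from each of its members. Section 4 proves Theorem \ref{main}. Three elementary estimates are placed in the Appendix.

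\section{Conformal Formulation and Variational Identities}

In this section we reduce the minimization to a problem for the curve alone, and we write that problem in terms of three polynomials on a Hilbert space.

Denote by $\langle f\rangle$ the mean of $f$ over the circle $\zeta=e^{i\theta}$, and by $f_n$ the coefficient of $\zeta^{-n}$ in $f$. Let $\sB$ be the real Hilbert space of series $b=\sum_{n\ge2}b_n\zeta^{-n}$, $b_n\in\mathbb C$, with $\|b\|^2=\sum|b_n|^2=\langle|b|^2\rangle<\infty$. We also use
\[
[f,g]=\Re\sum_{n\ge2}\frac{f_n\overline{g_n}}{n-1},\qquad \|f\|_*^2=[f,f],\qquad f_{\ge k}=\sum_{n\ge k}f_n\zeta^{-n}.
\]
For $b\in\sB$ put $G=1+b$, $q=G^2-1=2b+b^2$, and
\[
\ell(b)=1+\|b\|^2,\qquad \alpha(b)=1-\|q\|_*^2,\qquad N(b)=1+2\Re b_2 .
\]
By Lemma \ref{carleman}, these are continuous polynomials on $\sB$. Note that $\alpha\le1-4|b_2|^2$.

Let $\Gamma$ be admissible, $z=z_\Gamma$ and $a=z'(\infty)$. By the Kellogg--Warschawski theorem \cite[Chapter 3]{Pom}, $z'$ extends to a H\"older continuous function without zeros on $\overline E$. Since $z'/a=1+O(\zeta^{-2})$, there is a unique $b\in\sB$ with $z'=aG^2$, and $G$ and $1/G$ are bounded. Up to translation,
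\begin{equation}\label{z}
z=a\Big(\zeta-\sum_{n\ge2}\frac{q_n}{n-1}\zeta^{1-n}\Big).
\end{equation}
Define the total mass $M(\Gamma)=\int_\Omega|\nabla\varphi_\Gamma|^2+\rho\pi$, whose first term is the added mass. The following formulas are classical; compare \cite{PS}.

\begin{lemma}\label{formulas}
For an admissible curve, set $m=a^2N$. Then
\[
a=\alpha^{-1/2}\ge1,\qquad |\Gamma|=2\pi a\ell,\qquad M=\pi(2m-1+\rho).
\]
Moreover $|\nabla\varphi_\Gamma-e_1|=2|\sin\theta|/|G|^2$ at the point $z(e^{i\theta})$, and
\begin{equation}\label{phi}
\varphi_\Gamma\circ z=-a\Re\Big(\zeta^{-1}+\sum_{n\ge2}\frac{q_n}{n-1}\zeta^{1-n}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Parseval's identity gives $|\Gamma|=2\pi a\langle|G|^2\rangle=2\pi a\ell$ and $|D|=\pi\Re\langle\bar z\zeta z'\rangle=\pi a^2\alpha$. The right side of \eqref{phi} equals $\Re z-a\Re(\zeta+\zeta^{-1})$. The second term has zero normal derivative on $\partial E$, which proves \eqref{phi} and the formula for the relative speed. The Dirichlet integral of \eqref{phi} is $\pi a^2\|q+\zeta^{-2}\|_*^2=\pi a^2(2N-\alpha)$.
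\end{proof}

We next eliminate the potentials. For a state $u$ and numbers $c,P$, define
\[
W_c(u)^2=\int_\Omega|\nabla\Phi-c\nabla\varphi_\Gamma|^2+\rho\int_D|\nabla\Psi-ce_1|^2,
\qquad \cE_P(\Gamma)=|\Gamma|+\frac{P^2}{2M(\Gamma)} .
\]

\begin{lemma}\label{split}
Let $c'=\cP_1/M$. For every state and every $c\in\mathbb R$,
\begin{gather}
\cH-c\cP_1=|\Gamma|-\tfrac12c^2M+\tfrac12W_c^2,\label{s1}\\
\cH=\cE_{\cP_1}(\Gamma)+\tfrac12W_{c'}^2,\qquad W_c^2=W_{c'}^2+M(c-c')^2.\label{s2}
\end{gather}
The infimum of $\cH$ on $\{\cP=Pe_1\}$ equals the infimum of $\cE_P$ over admissible curves.
\end{lemma}

\begin{proof}
Green's formula gives $\cP_1=\int_\Omega\nabla\Phi\cdot\nabla\varphi_\Gamma+\rho\int_D\partial_1\Psi$. Hence $W_c^2=2(\cH-|\Gamma|)-2c\cP_1+c^2M$, and the identities follow. In particular $\cH\ge\cE_P(\Gamma)$ when $\cP_1=P$.

Conversely, rotate a given curve so that $e_1$ is an eigenvector for the largest eigenvalue of its symmetric added mass tensor. This does not increase $\cE_P$. For the rotated curve and $c=P/M$, the state $(\Gamma,c\varphi_\Gamma,cx_1)$ has impulse $Pe_1$ and energy $\cE_P(\Gamma)$.
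\end{proof}

The reduced problem has two natural multipliers. For $\mu,\nu\in\mathbb R$ set
\[
F=\ell+\nu\alpha-\mu N,\qquad Z=\ell+2\nu\alpha-2\mu N .
\]
We call $(b,\mu,\nu)$ a \emph{critical triple} if $DF(b)=0$ and $Z(b)=0$. In coordinates, $DF(b)=0$ reads
\begin{equation}\label{EL}
b_n=\mu\delta_{n2}+2\nu\sum_{j\ge0}\frac{q_{n+j}\overline{G_j}}{n+j-1},\qquad n\ge2 .
\end{equation}
Using Lemma \ref{formulas}, we regard $a$, $|\Gamma|$ and $M$ as smooth functions on $\{\alpha>0\}\subset\sB$.

\begin{lemma}\label{lagrange}
If $\mu=ac^2/2$ and $Z=0$ at a point $b$, then at that point
\begin{equation}\label{DJ}
D\big(|\Gamma|-\tfrac12c^2M\big)=2\pi a\,DF .
\end{equation}
Every admissible minimizer of $\cE_P$ gives a critical triple with $\mu=ac^2/2$, where $c=P/M$.
\end{lemma}

\begin{proof}
The left side of \eqref{DJ} is $2\pi\big((\ell-2\mu N)Da+aD\ell-a\mu DN\big)$. Insert $\ell-2\mu N=-2\nu\alpha$ and $Da=-aD\alpha/(2\alpha)$ to obtain \eqref{DJ}.

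For a minimizer, define $\nu$ by $Z=0$. If $v\in\sB$ is a polynomial in $\zeta^{-1}$, the map \eqref{z} associated with $b+sv$ is a $C^{1,\gamma}$-small perturbation of $z$ for small $s$, so it gives an admissible curve. Such $v$ are dense, hence $D\cE_P=0$. Finally, $D\cE_P$ equals the left side of \eqref{DJ} when $c=P/M$.
\end{proof}

The last lemma of this section links critical triples to equation \eqref{steady}. It also lets us evaluate $Z$ at a single boundary point.

\begin{lemma}\label{bernoulli}
Suppose that $G$ is holomorphic and zero-free near $\overline E$, and that $DF(b)=0$. Then, on $\partial E$,
\begin{equation}\label{B}
|G|^2\Big(1+2\Re\frac{\zeta G'}{G}\Big)+2\nu|G|^4-4\mu\sin^2\theta=Z(b).
\end{equation}
If also $Z(b)=0$, $\mu\ge0$, and $b$ comes from an admissible curve, then this curve solves \eqref{steady} with $c^2=2\mu/a$.
\end{lemma}

\begin{proof}
For $z=a\zeta+a_0+a_1\zeta^{-1}+\cdots$ with $z'=aG^2$ and arbitrary $a>0$, let
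\[
\Lambda(z)=\langle|z'|\rangle+\nu\Re\langle\bar z\zeta z'\rangle-\mu(a^2-a\Re a_1)=a\ell+a^2(\nu\alpha-\mu N).
\]
At $a=1$, vary $z$ in the direction $\zeta z'f$, where $f$ is a polynomial in $\zeta^{-1}$ with $f_0$ real. Since $DF(b)=0$, the second expression gives $\delta\Lambda=Zf_0=Z\langle\Re f\rangle$. The three terms of the first expression vary according to
\begin{gather*}
\delta|z'|=|G|^2\Big(1+2\Re\frac{\zeta G'}G\Big)\Re f+\partial_\theta\big(|G|^2\Im f\big),\\
\delta\Re\langle\bar z\zeta z'\rangle=2\langle|G|^4\Re f\rangle,\qquad
\delta(a^2-a\Re a_1)=2f_0-\Re f_2=\langle4\sin^2\theta\,\Re f\rangle .
\end{gather*}
As $\Re f$ is an arbitrary real trigonometric polynomial, \eqref{B} follows. The tangent angle of the curve has $\theta$-derivative $1+2\Re(\zeta G'/G)=a|G|^2\kappa$. Thus $Z=0$ gives $a\kappa=4\mu\sin^2\theta/|G|^4-2\nu$, which is \eqref{steady} by Lemma \ref{formulas}.
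\end{proof}

\section{The Steady Branch and Sharp Isoperimetric Inequalities}

We now solve \eqref{EL} and attach a global inequality to each solution. As in the computations of \cite{Sha}, the unknowns are coefficients of the conformal map. The point is that, all the way to pinch-off, the higher coefficients are determined by the first one through a contraction.

We look for $b=\beta\zeta^{-2}+h$, where $\beta$ is real and $h=\sum_{n\ge4,\ n\text{ even}}h_n\zeta^{-n}$ has real coefficients. We use the algebra norm $\|f\|_w=\sum2^{n/2}|f_n|$ and the rectangles
\[
\cR_-=[0,\tfrac13]\times[-\tfrac12,0],\qquad \cR_+=[0,\tfrac12]\times[0,\tfrac18]
\]
in the $(\beta,\nu)$-plane. Put $\omega=2|\nu|/(3-4\nu)$. Then $\omega\le\min\{\frac15,\frac23|\nu|\}$ on $\cR_-$, and $\omega\le\frac1{10}$ on $\cR_+$.

\begin{lemma}\label{slave}
There are continuous functions $h(\beta,\nu)$ and $\mu(\beta,\nu)$ on $\cR_-\cup\cR_+$, smooth on each rectangle, such that $b(\beta,\nu)=\beta\zeta^{-2}+h$ solves \eqref{EL}. They satisfy $\|h\|_w\le\frac15$, and $h=0$ when $\beta\nu=0$. On $\cR_-$,
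\begin{equation}\label{hminus}
\|h\|_w\le\omega,\qquad\|\partial_\beta h\|_w\le10\omega .
\end{equation}
On $\cR_+$, each $h_n$ is nonnegative and nondecreasing in $\beta$ and $\nu$, and
\begin{equation}\label{hplus}
\|h\|_w\le0.8\beta^2,\qquad\|\partial_\beta h\|_w\le1.4,\qquad\|\partial_\nu h\|_w\le15\beta^2 .
\end{equation}
\end{lemma}

\begin{proof}
The equations \eqref{EL} with odd $n$ hold trivially, and the one with $n=2$ defines $\mu$. Since $q_n=2h_n+(b^2)_n$ for $n\ge4$, the others are equivalent to
\begin{equation}\label{fix}
h_n=\frac{2\nu}{n-1-4\nu}X_n,\qquad X_n=(b^2)_n+\sum_{j\ge2}\frac{n-1}{n+j-1}\,q_{n+j}b_j .
\end{equation}
If $\|h\|_w\le H$, then $\|b\|_w\le2\beta+H$ and $\sum2^{-j/2}|b_j|\le\beta/2+H/16$. Hence
\[
\|X\|_w\le R(\beta,H):=(2\beta+H)^2+\big(2H+(2\beta+H)^2\big)\Big(\frac\beta2+\frac H{16}\Big).
\]
The same multilinear estimates bound $D_hX$ and $\partial_\beta X$ by $R_H$ and $R_\beta$. For $H=\frac15$, evaluation at the largest value of $\beta$ gives
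\[
\begin{array}{llll}
R\le0.96,&R_H\le2.48,&R_\beta\le4.67&\text{if }\beta\le\frac13,\\[2pt]
R\le1.93,&R_H\le3.67,&R_\beta\le6.98&\text{if }\beta\le\frac12.
\end{array}
\]
The factor in front of $X_n$ has modulus at most $\omega$. On both rectangles, \eqref{fix} therefore maps the ball $\|h\|_w\le\frac15$ into itself with Lipschitz constant at most $\frac12$. The fixed point is smooth in the parameters, with $\|h\|_w\le\omega R$ and $\|\partial_\beta h\|_w\le2\omega R_\beta$. This proves \eqref{hminus} and the second bound in \eqref{hplus}.

On $\cR_+$ the $\nu$-derivative of the factor is $2(n-1)/(n-1-4\nu)^2\le0.96$. Thus $\|\partial_\nu h\|_w\le2\cdot0.96\cdot1.93<3.75$. The iterates of \eqref{fix} starting from $0$ are power series in $(\beta,\nu)$ with nonnegative coefficients. They are divisible by $\beta^2$ and increase coefficientwise. This gives the positivity and monotonicity of $h_n$, and shows that $h_n/\beta^2$ and $\partial_\nu h_n/\beta^2$ are nondecreasing in $\beta$. Evaluating at $\beta=\frac12$ gives the other two bounds.
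\end{proof}

For these solutions $G$ is holomorphic in $|\zeta|>2^{-1/2}$, and $|b|\le0.55$ on $\overline E$. So Lemma \ref{bernoulli} applies. Taking $\theta=0$ in \eqref{B}, we find
\begin{equation}\label{Theta}
\Theta(\beta,\nu):=\frac{Z}{G(1)}=1-3\beta+2\nu G(1)^3-\sum_{n\ge4}(2n-1)h_n .
\end{equation}
It remains to solve this scalar equation and to decide which of the resulting curves are embedded.

\begin{prop}\label{branch}
There are numbers $0<\nu_*<\nu_1<\frac18$ with the following properties.
\begin{enumerate}
\item[(a)] The zero set of $\Theta$ in $\cR_-\cup\cR_+$ is the graph of a continuous function $\beta(\nu)$ on $[-\frac12,\nu_1]$. This function vanishes only at $\nu=-\frac12$, and increases from $\frac13$ to $\frac12$ on $[0,\nu_1]$.
\item[(b)] The map \eqref{z} associated with $b^\nu=b(\beta(\nu),\nu)$ is injective on $\overline E$ if and only if $\nu<\nu_*$. For $\nu=\nu_*$ we have $z(1)=z(-1)$.
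\item[(c)] For $-\frac12<\nu\le\nu_*$ we have $\alpha>0$, $\mu>0$ and $\nu\le\frac25\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For even series starting at $n=4$ we have $\sum|f_n|\le\frac14\|f\|_w$ and $\sum(2n-1)|f_n|\le\frac74\|f\|_w$. On $\cR_-$, \eqref{hminus} and $|\nu|\ge\frac32\omega$ give
\[
\partial_\beta\Theta\le-3-6|\nu|(0.95)^2\cdot\tfrac12+17.5\omega\le-3+13.5\omega<0 .
\]
Also $\Theta(0,\nu)=1+2\nu\ge0$ and $\Theta(\frac13,\nu)\le-2|\nu|+\frac74\omega\le0$. So there is exactly one zero in $\cR_-$ for each $\nu\in[-\frac12,0]$.

On $\cR_+$, \eqref{hplus} and the inequality $2(1+\beta)^3\ge27\beta^2$ give
\[
\partial_\beta\Theta\le-3+\tfrac34(1.55)^2(1.35)<0,\qquad
\partial_\nu\Theta\ge2(1+\beta)^3-26.25\beta^2>0 .
\]
We have $\Theta(\beta,0)=1-3\beta$. At $\beta=\frac12$ we use $G(1)^3\ge\frac{27}8+\frac{27}4\sum h_n$ to get
\[
\Theta(\tfrac12,\tfrac18)\ge\frac{11}{32}-\sum\Big(2n-\frac{43}{16}\Big)h_n\ge\frac{11}{32}-\frac{85}{64}\cdot\frac15>0 .
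\]
Define $\nu_1$ by $\Theta(\frac12,\nu_1)=0$. Then (a) follows from these monotonicity properties. The function $\beta(\nu)$ is continuous because its graph is compact.

(b) Take $a=1$. By the argument principle, $z$ is injective on $\overline E$ once $z(e^{i\theta})$ is a positively oriented Jordan curve.

If $\nu\le0$, then $Z=0$ and $\alpha\le1$ give
\begin{equation}\label{mupos}
2\mu N=\ell+2\nu\alpha\ge\|b\|^2 .
\end{equation}
By \eqref{B}, the derivative $1+2\Re(\zeta G'/G)$ of the tangent angle is then nonnegative. Its mean is $1$, since $G$ has no zeros. Hence the curve is a positively oriented convex Jordan curve.

Now let $\nu\ge0$, so that $\beta\ge\frac13$, all $q_n\ge0$, and $\|q_{\ge4}\|_w\le1.84$. The curve $z(e^{i\theta})=x+iy$ is symmetric about both axes, with $y(0)=0=x(\frac\pi2)$. Let $0<\theta<\frac\pi2$. For even $n$ we have $|\cos(n-1)\theta|\le(n-1)\cos\theta$, so
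\[
y'(\theta)=(1+2\beta)\cos\theta+\sum_{n\ge4}q_n\cos(n-1)\theta\ge\big(\tfrac53-\tfrac34\cdot1.84\big)\cos\theta>0 .
\]
Furthermore,
\[
\frac{x(\theta)}{\cos\theta}-x(0)=\sum_{k\ge2}\frac{2q_{2k}}{2k-1}\,\frac{\sin k\theta\,\sin(k-1)\theta}{\cos\theta}.
\]
The term $k=2$ equals $\frac43q_4\sin^2\theta\ge\frac43\beta^2\sin^2\theta$. One of $k$ and $k-1$ is even, so the last quotient has modulus at most $k(k-1)\sin^2\theta$. The terms with $k\ge3$ thus contribute at most $0.3\|q_{\ge6}\|_w\sin^2\theta$ in modulus. With $H=\|h\|_w$,
\[
\|q_{\ge6}\|_w\le2H+4\beta H+H^2\le4.2H\le3.36\beta^2 .
\]
It follows that $x(\theta)>x(0)\cos\theta$.

If $x(0)>0$, the arc $0<\theta<\frac\pi2$ is a graph in the open first quadrant, and the whole curve is a positively oriented Jordan curve. If $x(0)=0$, then $z(1)=z(-1)$. If $x(0)<0$, then $x$ vanishes at some $\theta_0\in(0,\frac\pi2)$, because $x'(\frac\pi2)=-G(i)^2<0$. In that case $\theta_0$ and $\pi-\theta_0$ have the same image.

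Finally, $x(0)=1-\sum q_n/(n-1)$ is strictly decreasing in $\nu\in[0,\nu_1]$, by (a) and Lemma \ref{slave}. It equals $\frac8{27}$ at $\nu=0$ and is negative at $\nu_1$, where $q_2=1$. We let $\nu_*$ be its zero.

(c) For $\nu\le0$ the claims follow from (b) and \eqref{mupos}. For $0<\nu\le\nu_*$ we have $\pi\alpha=4\int_0^{\pi/2}xy'\,d\theta>0$. Then $Z=0$ gives $\mu\ge(1+\beta^2)/(2+4\beta)\ge\frac5{16}$, while $\nu\le\frac18$.
\end{proof}

For $-\frac12\le\nu<\nu_*$, let $\Gamma^\nu$ be the admissible curve defined by $b^\nu$. By Lemma \ref{bernoulli}, it translates steadily with speed $c(\nu)=(2\mu/a)^{1/2}$. By symmetry its impulse is $P(\nu)e_1$, where $P(\nu)=c(\nu)M(\Gamma^\nu)$. The function $P(\nu)$ extends continuously to $[-\frac12,\nu_*]$, and $P(-\frac12)=0$. The curve $\Gamma^{-1/2}$ is the unit circle. The curve $\Gamma^0$ is McLeod's, with
\begin{equation}\label{mcleod}
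b^0=\tfrac13\zeta^{-2},\qquad\mu=\tfrac13,\qquad\alpha=\tfrac{134}{243},\qquad 2m-1=\tfrac{338}{67}>5 .
\end{equation}

We can now prove the central inequality. Quantities with a tilde refer to a competitor $\tilde\Gamma$ or to its series $\tilde b$.

\begin{prop}\label{iso}
Let $(b,\mu,\nu)$ be a critical triple that comes from an admissible curve $\Gamma$. Assume that $\nu\le0$, or that $\Gamma=\Gamma^\nu$ with $0<\nu<\nu_*$. Then there is $\delta>0$ such that every admissible curve $\tilde\Gamma$ satisfies
\begin{equation}\label{I}
\Big(\frac{|\tilde\Gamma|}{2\pi}\Big)^2\ge2\ell(\mu\tilde m-\nu)+\delta\|\tilde b-b\|^2 ,
\end{equation}
with equality for $\tilde\Gamma=\Gamma$.
\end{prop}

\begin{proof}
Put $v=\tilde b-b$. Since $Z(b)=0$, we have $F(b)=\ell/2$, and therefore
\begin{equation}\label{Q}
Q:=\tilde\ell^2-2\ell(\mu\tilde N-\nu\tilde\alpha)=(\tilde\ell-\ell)^2+2\ell\big(F(\tilde b)-F(b)\big).
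\end{equation}
It suffices to prove $Q\ge\delta\|v\|^2$ and to multiply by $\tilde a^2=1/\tilde\alpha\ge1$.

\emph{The case $\nu\le0$.} First let $v\in\sB$ be any polynomial. Then $v'=v+v^2/(2G)$ belongs to $\sB$, with $v_2'=v_2$ and $2Gv'=\tilde q-q$. We compute
\[
\tilde\ell-\ell-D\ell\,v'=2\Big\langle|G|^2\Big(\Im\frac vG\Big)^2\Big\rangle,\qquad
\tilde\alpha-\alpha-D\alpha\,v'=-\|\tilde q-q\|_*^2,
\]
and $\tilde N-N=DN\,v'$. Since $v/G$ is holomorphic and vanishes at infinity, $\langle(v/G)^2\rangle=0$. Hence $2\langle(\Im(v/G))^2\rangle=\langle|v/G|^2\rangle$. Using $DF(b)v'=0$ and $\nu\le0$, we obtain
\[
F(\tilde b)-F(b)\ge\frac{\inf|G|^2}{\sup|G|^2}\,\|v\|^2 .
\]
This extends to all $v\in\sB$ by continuity, and \eqref{Q} gives the claim.

\emph{The case $\nu>0$.} Here $\frac13\le\beta\le\frac12$ and $\|b\|^2\le\beta^2+\frac1{400}$, so $\|b\|\le0.53$. If $\|\tilde b\|\le\frac23$, the claim follows from \eqref{Q} and Lemma \ref{convex}. If $r=\|\tilde b\|>\frac23$, then
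\[
\frac{\tilde N}{\tilde\ell^2}\le\frac{1+2r}{(1+r^2)^2}\le\frac{189}{169}.
\]
On the other hand, $Z=0$, $\nu\le\frac18$ and $\alpha\le1-4\beta^2$ give
\[
2\ell\mu=\frac\ell N(\ell+2\nu\alpha)\le\frac{1.0025+\beta^2}{1+2\beta}\cdot1.2525\le0.67\cdot1.2525<0.84 .
\]
Since $\nu\tilde\alpha\ge0$, we get $Q\ge0.06\,\tilde\ell^2$. Finally $\|v\|\le r+0.53\le1+r^2=\tilde\ell$.
\end{proof}

\section{Global Minimality and Orbital Stability}

Inequality \eqref{I} bounds the length of any competitor from below in terms of its added mass. The minimization of $\cE_P$ thereby becomes a problem in one real variable, which we solve first.

\begin{prop}\label{coercive}
Let $0\le\rho\le3$, $-\frac12<\nu<\nu_*$ and $P=P(\nu)$. For every $E_0>0$ there is $C>0$ such that
\[
\|\tilde b-b^\nu\|^2\le C\big(\cE_P(\tilde\Gamma)-\cE_P(\Gamma^\nu)\big)
\]
for all admissible curves with $\cE_P(\tilde\Gamma)\le E_0$.
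\end{prop}

\begin{proof}
Quantities without a tilde refer to $\Gamma^\nu$. Note that $m=N/\alpha>1$ and $\tau:=\nu/\mu\le\frac25$. For $s\ge1$ define
\[
L(s)=2\pi\sqrt{2\ell(\mu s-\nu)},\qquad f(s)=L(s)+\frac{P^2}{2\pi(2s-1+\rho)} .
\]
Equality in \eqref{I} gives $L(m)=2\pi a\ell$. Hence $f(m)=\cE_P(\Gamma^\nu)$ and $f'(m)=2\pi\mu/a-\pi c^2=0$. The sign of $f'(s)$ is that of $g(s)-g(m)$, where $g(s)=(2s-1+\rho)^4/(s-\tau)$. We have $g'(s)>0$ exactly when $6s>8\tau-1+\rho$. This holds for $s\ge1$, since the right side is at most $5.2$. So $f\ge f(m)$ on $[1,\infty)$.

If $\tilde m\ge1$, then \eqref{I} yields
\[
\cE_P(\tilde\Gamma)-\cE_P(\Gamma^\nu)\ge|\tilde\Gamma|-L(\tilde m)\ge\frac{|\tilde\Gamma|^2-L(\tilde m)^2}{2|\tilde\Gamma|}\ge\frac{2\pi^2\delta}{|\tilde\Gamma|}\|\tilde b-b^\nu\|^2,
\]
and $|\tilde\Gamma|\le E_0$. The same chain shows that the unit circle, for which $\tilde m=1$ and $\tilde b=0$, has strictly larger energy than $\Gamma^\nu$.

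If $\tilde m<1$, the isoperimetric inequality shows that $\cE_P(\tilde\Gamma)$ is at least the energy of the unit circle. The energy gap is then bounded below by a positive constant, while $\|\tilde b\|^2\le E_0/(2\pi)$.
\end{proof}

With this estimate in hand, we turn to the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We divide the argument into four steps.

\medskip\noindent\textbf{Step 1: Minimizers below the threshold.}
By Proposition \ref{coercive}, $\Gamma^\nu$ is the only minimizer of $\cE_{P(\nu)}$, up to translation. By \eqref{s2}, the corresponding steady state is the only minimizer of $\cH$ at impulse $P(\nu)e_1$.

If $P(\nu)=P(\nu')$, uniqueness gives $b^\nu=b^{\nu'}$, and then $\Theta=0$ in \eqref{Theta} gives $\nu=\nu'$. So $P(\nu)$ is continuous, injective and positive on $(-\frac12,\nu_*)$, and tends to $0$ at the left endpoint. It is therefore a homeomorphism onto $(0,P_*)$, where $P_*=P(\nu_*)<\infty$. Together with Proposition \ref{branch}, this proves (i).

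\medskip\noindent\textbf{Step 2: The sign of the multiplier at large impulse.}
Suppose that $\cH$ has a minimizer at impulse $Pe_1$ with $P>P(0)$. To prove (ii), we must show that $P<P_*$. By Lemmas \ref{split} and \ref{lagrange}, its curve $\Gamma$ minimizes $\cE_P$ and gives a critical triple $(b,\mu,\nu)$. Let $m_0$ and $M_0$ refer to McLeod's curve $\Gamma^0$. Adding
\[
\cE_P(\Gamma)\le\cE_P(\Gamma^0),\qquad\cE_{P(0)}(\Gamma^0)\le\cE_{P(0)}(\Gamma)
\]
gives $(P^2-P(0)^2)(M^{-1}-M_0^{-1})\le0$. Thus $m\ge m_0$.

Assume that $\nu\le0$. Applying \eqref{I} for $\Gamma$ to the competitor $\Gamma^0$, we get
\[
\frac{|\Gamma^0|^2}{m_0}\ge8\pi^2\ell\Big(\mu+\frac{|\nu|}{m_0}\Big)\ge8\pi^2\ell\Big(\mu+\frac{|\nu|}{m}\Big)=\frac{|\Gamma|^2}{m}.
\]
But \eqref{I} for $\Gamma^0$ says that $|\Gamma|^2/m>|\Gamma^0|^2/m_0$ unless $b=b^0$. So $b=b^0$. Then \eqref{EL} with $n=4$ and $n=2$ gives $\nu=0$ and $\mu=\frac13$. This means $P=P(0)$, a contradiction. Hence $\nu>0$.

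\medskip\noindent\textbf{Step 3: Every such minimizer lies on the branch.}
Let $Y^2=2m-1$, so that $Y^2>5$ by \eqref{mcleod}. The ellipse with semi-axes $1/Y$ along $e_1$ and $Y$ along $e_2$ has added mass $\pi Y^2$, the same as $\Gamma$. By minimality and Lemma \ref{ellipse}, $|\Gamma|^2\le16(Y^2+1)=32m$. This gives
\[
\ell\le\frac{\sqrt{8N}}\pi\le\frac{N+2}\pi .
\]
Write $\beta=\Re b_2$ and $s=\|b\|^2$. Then $0\le s\le(2\beta+3-\pi)/\pi$, and $\alpha>0$ implies $\beta<\frac12$. It follows that
\begin{equation}\label{small}
0<\beta<\tfrac12,\qquad s\le0.55\beta,\qquad\|b\|\le0.53 .
\end{equation}

We claim that $\nu\le\frac18$. The identity $DF(b)b=0$ reads $s=\mu\beta+\nu(\|q\|_*^2+[q,b^2])$. Eliminating $\mu$ by $Z=0$, we obtain
\[
\nu B=s-\frac{(1+s)\beta}{2N},\qquad B=\Big(1-\frac\beta N\Big)\|q\|_*^2+\frac\beta N+[q,b^2].
\]
Let $\eta=\|q_{\ge4}\|_*$. Then $\|q\|_*^2\ge4\beta^2+\eta^2$, and $[q,b^2]\ge-\eta s$ by Lemma \ref{carleman}. Since $N=1+2\beta$ and $\beta/N\le\frac14$,
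\[
B\ge\beta N+\tfrac34\eta^2-\eta s\ge\beta N-\tfrac13s^2>0 .
\]
The claim thus follows from
\[
s-\frac{(1+s)\beta}{2N}+\frac{s^2}{24}\le\beta\Big(0.419-\frac{0.3625}N\Big)\le\frac{\beta N}8 .
\]
For the first inequality, note that the left side increases with $s$, insert $s=0.55\beta$, and use $1+0.55\beta=0.725+0.275N$. The second holds because $N/8+0.3625/N\ge2\sqrt{0.3625/8}>0.42$.

Adding the inequality of Lemma \ref{convex} to the one with its two arguments exchanged gives
\begin{equation}\label{mono}
\big(DF(\tilde b)-DF(b)\big)(\tilde b-b)\ge\tfrac1{80}\|\tilde b-b\|^2\qquad\text{if }\|\tilde b\|\le0.53 .
\end{equation}
Conjugating the coefficients of $b$ produces another critical point of $F$, so \eqref{mono} shows that $b_2=\beta$ is real. Now take $\tilde b=b(\beta,\nu)$ from Lemma \ref{slave}. Then $(\tilde b-b)_2=0$, and both series solve \eqref{EL} for $n\ge3$. The left side of \eqref{mono} vanishes, so $b=b(\beta,\nu)$ and $\mu=\mu(\beta,\nu)$. Since $Z=0$ and $\Gamma$ is admissible, Proposition \ref{branch} gives $b=b^\nu$ and $\nu<\nu_*$. Therefore $P=P(\nu)<P_*$, which proves (ii).

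\medskip\noindent\textbf{Step 4: Stability.}
Fix $P=P(\nu)\in(0,P_*)$, and let $b,c,M$ refer to $u_P$. For a state $u$ with curve $\tilde\Gamma$, put
\[
\Xi(u)=\|\tilde b-b\|+W_c(u).
\]
The map $\tilde b\mapsto\sqrt{z'_{\tilde\Gamma}}=\tilde\alpha^{-1/4}(1+\tilde b)$ is smooth near $b$, and division by the mean gives a smooth left inverse. By \eqref{phi} and Lemma \ref{carleman}, $\nabla(\varphi_{\tilde\Gamma}\circ z_{\tilde\Gamma})\in L^2(E)$ depends smoothly on $\tilde b$. The Dirichlet integral is conformally invariant. Hence $\Xi(u)$ and $d(u,u_P)$ are comparable whenever one of them is small, and it suffices to estimate $\Xi$.

Let $\varepsilon_0=\Xi(u(0))$ be small. Consider the conserved quantities
\[
p=\cP_1(u)-P,\qquad\mathcal L=\cH(u)-\cH(u_P)-cp .
\]
By \eqref{s2}, $|\cP_1-c\tilde M|\le\tilde M^{1/2}W_c$, so $|p|\le C\varepsilon_0$. By \eqref{DJ}, the smooth function $|\tilde\Gamma|-\frac12c^2\tilde M$ has a critical point at $b$. Then \eqref{s1} at $t=0$ gives $\mathcal L\le C\varepsilon_0^2$.

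At any later time, \eqref{s2} yields
\begin{equation}\label{lyap}
\mathcal L=\cE_P(\tilde\Gamma)-\cE_P(\Gamma^\nu)+pP\Big(\frac1{\tilde M}-\frac1M\Big)+\frac{p^2}{2\tilde M}+\frac12W_{c'}^2 .
\end{equation}
We have $1/\tilde M\le2\cH/\cP_1^2\le C$. So \eqref{lyap} first shows that $\cE_P(\tilde\Gamma)-\cE_P(\Gamma^\nu)\le C\varepsilon_0$, and Proposition \ref{coercive} gives $\|\tilde b-b\|^2\le C\varepsilon_0$. For small $\varepsilon_0$ this implies $|\tilde M-M|\le C\|\tilde b-b\|$. Returning to \eqref{lyap} and using Proposition \ref{coercive} again, we find
\[
\|\tilde b-b\|^2+W_{c'}^2\le C\varepsilon_0^2+C\varepsilon_0\|\tilde b-b\| .
\]
Hence $\|\tilde b-b\|+W_{c'}\le C\varepsilon_0$. Finally $|c'-c|\le C(|p|+|\tilde M-M|)\le C\varepsilon_0$, and \eqref{s2} gives $W_c\le C\varepsilon_0$. All constants are independent of $t$, which proves (iii).
\end{proof}

The bound on the density entered only through Proposition \ref{coercive}. We do not claim that the value $3$ is optimal, but the restriction cannot be dropped.

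\begin{remark}\label{heavy}
The shapes $\Gamma^\nu$ and the speeds $c^2=2\mu\sqrt\alpha$ do not depend on $\rho$. By \eqref{mcleod}, $c(0)^2>0.49$. At $\nu_*$ we have $1-2\beta=\sum_{n\ge4}q_n/(n-1)\le1.84/12$, so $\beta\ge0.42$. Also $\mu\le\beta$ by \eqref{EL}. Thus $c(\nu_*)^2\le2\beta\sqrt{1-4\beta^2}<0.46$, and the speed is not monotone along the branch. For $\rho\le3$, stability therefore persists beyond the maximal speed. For large $\rho$, the impulse $P(\nu)=\pi c(2m-1+\rho)$ is not injective, so the curves $\Gamma^\nu$ cannot all be unique minimizers.
\end{remark}

\section*{Appendix}

We prove here the three estimates that were used above. The first is a form of Carleman's inequality \cite{Car}.

\begin{alemma}\label{carleman}
For $f,g\in\sB$ we have $\|fg\|_*\le\|f\|\,\|g\|$.
\end{alemma}

\begin{proof}
The coefficient $(fg)_n$ vanishes for $n<4$ and is a sum of $n-3$ terms otherwise. Hence $|(fg)_n|^2\le(n-1)\sum_j|f_j|^2|g_{n-j}|^2$. Divide by $n-1$ and sum over $n$.
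\end{proof}

The second estimate shows that the convexity of the perimeter outweighs the area term for all multipliers that occur.

\begin{alemma}\label{convex}
Let $0\le\nu\le\frac18$, $\mu\in\mathbb R$, $\|b\|\le0.53$ and $\|\tilde b\|\le\frac23$. Then $v=\tilde b-b$ satisfies
\[
F(\tilde b)-F(b)-DF(b)v\ge\tfrac1{160}\|v\|^2 .
\]
\end{alemma}

\begin{proof}
Put $e=b+\tilde b$, so that $\tilde q-q=2Gv+v^2=2v+ev$. The left side equals
\[
\|v\|^2-\nu\big(\|2v+ev\|_*^2+2[q,v^2]\big).
\]
The products $ev$ and $v^2$ contain only modes $n\ge4$, and $\|v_{\ge4}\|_*^2\le\frac13\|v_{\ge4}\|^2$. By Lemma \ref{carleman} and $(x+y)^2\le3x^2+\frac32y^2$,
\[
\|2v+ev\|_*^2\le4|v_2|^2+2|v_3|^2+4\|v_{\ge4}\|^2+\tfrac32\|e\|^2\|v\|^2\le6.15\|v\|^2 .
\]
Likewise,
\[
2[q,v^2]\le2\|q_{\ge4}\|_*\|v\|^2\le2\Big(\frac2{\sqrt3}\|b\|+\|b\|^2\Big)\|v\|^2\le1.8\|v\|^2 .
\]
The lemma follows, since $1-7.95/8=1/160$.
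\end{proof}

The last estimate concerns the comparison curve in Step 3.

\begin{alemma}\label{ellipse}
If $Y^2\ge5$, the ellipse with semi-axes $Y$ and $1/Y$ has length at most $4\sqrt{Y^2+1}$.
\end{alemma}

\begin{proof}
Let $\epsilon=Y^{-2}\le\frac15$ and $g=(\cos^2\theta+\epsilon^2\sin^2\theta)^{1/2}\ge\epsilon$. The length is $4Y\int_0^{\pi/2}g\,d\theta$, and
\[
\int_0^{\pi/2}(g-\cos\theta)\,d\theta\le\int_0^{\pi/2}\frac{\epsilon^2\sin\theta}{\epsilon+\cos\theta}\,d\theta=\epsilon^2\log\Big(1+\frac1\epsilon\Big)\le\frac{\log6}5\,\epsilon\le0.36\,\epsilon .
\]
It remains to note that $(1+0.36\epsilon)^2\le1+\epsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amb} D. M. Ambrose, Well-posedness of vortex sheets with surface tension, \emph{SIAM J. Math. Anal.} 35 (2003), 211--244.

\bibitem{Ben72} T. B. Benjamin, The stability of solitary waves, \emph{Proc. R. Soc. Lond. A} 328 (1972), 153--183.

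\bibitem{Ben87} T. B. Benjamin, Hamiltonian theory for motions of bubbles in an infinite liquid, \emph{J. Fluid Mech.} 181 (1987), 349--379.

\bibitem{Car} T. Carleman, Zur Theorie der Minimalfl\"achen, \emph{Math. Z.} 9 (1921), 154--160.

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, Finite time singularities for water waves with surface tension, \emph{J. Math. Phys.} 53 (2012), 115622.

\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, \emph{J. Amer. Math. Soc.} 20 (2007), 829--930.

\bibitem{Gar} P. R. Garabedian, On the shape of electrified droplets, \emph{Comm. Pure Appl. Math.} 18 (1965), 31--34.

\bibitem{GSS} M. Grillakis, J. Shatah and W. Strauss, Stability theory of solitary waves in the presence of symmetry I, \emph{J. Funct. Anal.} 74 (1987), 160--197.

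\bibitem{HS} R. A. Hartunian and W. R. Sears, On the instability of small gas bubbles moving uniformly in various liquids, \emph{J. Fluid Mech.} 3 (1957), 27--47.

\bibitem{KTC} V. D. Kunz, S. Tanveer and D. G. Crowdy, A mathematical analogy between certain hollow vortex and bubble flows -- existence, uniqueness, and identical boundary shapes, arXiv:2610.07709.

\bibitem{LS} G. La Scala, 2D capillary liquid drops with constant vorticity: rotating waves existence and a conditional energetic stability result for rotating circles, arXiv:2603.05458.

\bibitem{McL} E. B. McLeod, The explicit solution of a free boundary problem involving surface tension, \emph{J. Rational Mech. Anal.} 4 (1955), 557--567.

\bibitem{Mei} D. I. Meiron, On the stability of gas bubbles rising in an inviscid fluid, \emph{J. Fluid Mech.} 198 (1989), 101--114.

\bibitem{MNS} D. Meyer, L. Niebel and C. Seis, Steady bubbles and drops in inviscid fluids, arXiv:2503.05503.

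\bibitem{Mie} A. Mielke, On the energetic stability of solitary water waves, \emph{Phil. Trans. R. Soc. Lond. A} 360 (2002), 2337--2358.

\bibitem{MRS} F. Murgante, E. Roulley and S. Scrobogna, Steady vortex sheets in presence of surface tension, arXiv:2410.12612.

\bibitem{NT} Q. Nie and S. Tanveer, The stability of a two-dimensional rising bubble, \emph{Phys. Fluids} 7 (1995), 1292--1306.

\bibitem{PS} G. P\'olya and G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Sha} P. N. Shankar, On the shape of a two-dimensional bubble in uniform motion, \emph{J. Fluid Mech.} 244 (1992), 187--200.

\bibitem{SZ} J. Shatah and C. Zeng, Local well-posedness for fluid interface problems, \emph{Arch. Ration. Mech. Anal.} 199 (2011), 653--705.

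\bibitem{Tan} S. Tanveer, Some analytical properties of solutions to a two-dimensional steadily translating inviscid bubble, \emph{Proc. R. Soc. Lond. A} 452 (1996), 1397--1410.

\bibitem{VK} J.-M. Vanden-Broeck and J. B. Keller, Deformation of a bubble or drop in a uniform flow, \emph{J. Fluid Mech.} 101 (1980), 673--686.

\end{thebibliography}

\end{document}
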